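\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\FA}{FA}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Genus Fillings]{Genus Fillings, Abelianization and the Word Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
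The homological Dehn function of a group measures the area needed to fill loops by surfaces of arbitrary genus. We prove that every finitely presented group embeds isometrically in a finitely presented group whose homological Dehn function is at most cubic. In particular, there is a finitely presented group with unsolvable word problem and polynomially bounded homological Dehn function. We also prove that every such example must contain a non-trivial perfect subgroup. As a further application, every countable group embeds in a group of type $\FP_2$ whose homological Dehn function is at most cubic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The word problem of a finitely presented group $G$ is governed by a filling problem. A word representing the identity traces a loop in the Cayley complex, and this loop bounds a disc. The {\bf Dehn function} $\delta_G(n)$ is the area needed to fill all loops of length at most $n$. It is classical that the word problem is solvable if and only if $\delta_G$ is bounded by a recursive function. Moreover, by a theorem of Birget, Olshanskii, Rips and Sapir \cite{BORS}, a finitely generated group embeds in a finitely presented group with polynomially bounded Dehn function if and only if its word problem is in NP.

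One can relax the filling problem by allowing surfaces of arbitrary genus in place of discs. Contreras and Fernandes \cite{CF} made this change in the path-space integration of a Lie algebroid, and proved a Hurewicz theorem: the effect of the handles is exactly to factor out commutators of loops. In a Cayley complex, if we keep track of area, the same change produces the {\bf homological Dehn function} $\FA_G$, which goes back to Baumslag, Miller and Short \cite{BMS} and to Gersten \cite{Ge96}. One always has $\FA_G\le\delta_G$, and one is led to ask:
\begin{itemize}
\item Does a recursive, or even polynomial, bound on $\FA_G$ imply that the finitely presented group $G$ has solvable word problem?
\item Which groups embed in finitely presented groups with polynomially bounded homological Dehn function?
\end{itemize}

The relation between $\FA_G$ and the word problem was studied by Gersten \cite{Ge99}. A linear, or even subquadratic, bound on $\FA_G$ forces $G$ to be hyperbolic \cite{Ge96,KK}. On the other hand, Abrams, Brady, Dani and Young \cite{ABDY} found finitely presented groups with $\FA_G(n)\preceq n^5$ and $\delta_G(n)\succeq e^n$. These are subgroups of CAT(0) groups, so their word problem is solvable. Brady, Kropholler and Soroko \cite{BKS} found groups of type $\FP_2$ with quartic homological Dehn function and unsolvable word problem, but these are not finitely presented. To our knowledge, both questions have remained open for finitely presented groups. Our main result answers them:

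\begin{theorem}
\label{thm:main}
Every finitely presented group embeds isometrically in a finitely presented group $G$ with
\[ \FA_G(n)\le Cn^3. \]
\end{theorem}

Here the word metrics and $\FA_G$ refer to an explicit presentation of $G$, and $C$ is an absolute constant. Together with Higman's embedding theorem, this gives:

\begin{corollary}
\label{cor:word}
There is a finitely presented group $G$ with $\FA_G(n)\le Cn^3$ which contains every recursively presented group. In particular, $G$ has unsolvable word problem and $\delta_G$ is not bounded by any recursive function.
\end{corollary}

Thus the finitely generated subgroups of finitely presented groups with polynomially bounded $\FA$ are exactly the recursively presented ones. The restriction to NP in \cite{BORS} disappears once genus is allowed.

The proof is a quantitative use of the principle from \cite{CF} that handles absorb commutators. Given a group $\Gamma$, we glue finitely many copies of $\Gamma\times\Gamma$ along their factors and diagonals. The gluing pattern is chosen so that every relation $w$ of $\Gamma$ becomes, after $O(|w|^2)$ elementary moves, a product of a fixed number of commutators of copies of $w$. Then $w$ bounds a surface of fixed genus and quadratic area, however large the least disc may be. The pattern is also sparse enough for the result to be non-positively curved, which allows us to fill all remaining loops.

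The handles of these surfaces generate perfect subgroups. Our second result shows that such subgroups cannot be avoided:

\begin{theorem}
\label{thm:perfect}
Let $G$ be a finitely presented group with no non-trivial perfect subgroup, for example a residually solvable one. Then $G$ has solvable word problem if and only if $\FA_G$ is bounded by a recursive function.
\end{theorem}

The surfaces in the proof of Theorem \ref{thm:main} never use the relators of $\Gamma$. Hence we also obtain a quantitative form of Leary's theorem \cite{Le2} that every countable group embeds in a group of type $\FP_2$:

\begin{theorem}
\label{thm:FP2}
Every countable group embeds in a group $G$ of type $\FP_2$ with $\FA_G(n)\le Cn^3$.
\end{theorem}

Several ingredients have precedents. That homology does not see relations lying in a perfect subgroup underlies the work of Bestvina and Brady \cite{BB}, and is used in \cite{ABDY,BKS,Le1}. Comparing the diagonal of $\Gamma\times\Gamma$ with the two factors is the mechanism behind the mitotic groups of Baumslag, Dyer and Heller \cite{BDH}. For $\Gamma=\Z$, our relations have the shape of the triangle relations of Dicks and Leary \cite{DL}. Gluing patterns without short cycles and without additive measures appear in the theory of orthomodular lattices \cite{Gr,Na}.

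Section \ref{sec:genus} introduces genus fillings. In Section \ref{sec:amalgams} we construct $G$ and fill the relations of $\Gamma$. Section \ref{sec:cubic} treats arbitrary loops and proves Theorems \ref{thm:main} and \ref{thm:FP2} and Corollary \ref{cor:word}. Theorem \ref{thm:perfect} is proved in Section \ref{sec:perfect}. Section \ref{sec:open} lists some problems, among them the quadratic case, which we do not settle. The gluing pattern is constructed in Appendix \ref{app}.

\section{Genus fillings}
\label{sec:genus}

Let $G$ be a group with a finite generating set $\cA$, and let $K$ be the kernel of the map $F(\cA)\to G$ from the free group. A word is {\bf null} if it represents an element of $K$. Fix a finite set $\cR$ of null words, which need not present $G$. The {\bf Cayley complex} is obtained from the Cayley graph by attaching a 2-cell along each $r\in\cR$ at each vertex. We write $|u|$ for the length of a word $u$.

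\begin{definition}
The {\bf genus area} $\Area_g(u)$ of a null word $u$ is the least $k$ for which there is an identity in $F(\cA)$ of the form
\begin{equation}
\label{eq:genus}
u=\prod_{i=1}^k p_i r_i^{\pm1}p_i^{-1}\cdot\prod_{j=1}^{l}[s_j,t_j],\qquad r_i\in\cR,\quad s_j,t_j\in K,
\end{equation}
with $l$ arbitrary. It is $\infty$ if there is no such identity. The {\bf homological Dehn function} is
\[ \FA_G(n):=\max\{\Area_g(u): u\text{ null},\ |u|\le n\}. \]
\end{definition}

The identity \eqref{eq:genus} describes a surface of genus $l$ in the Cayley complex, with $k$ cells and boundary $u$. The words $s_j,t_j$ are read along its handles. If $\cR$ presents $G$ and we insist on $l=0$, we recover $\delta_G$.

The next lemma is the discrete counterpart of \cite[Theorem 1.1]{CF}. It shows that our definition agrees with the usual one by chains.

\begin{lemma}
\label{lem:hurewicz}
Let $[u]$ be the 1-cycle traced by a null word $u$ starting at $1\in G$. Then $\Area_g(u)$ is the least $\ell^1$-norm of an integral cellular 2-chain with boundary $[u]$.
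\end{lemma}

\begin{proof}
The group $K$ is the fundamental group of the Cayley graph. By the Hurewicz theorem, $u\mapsto[u]$ identifies $K/[K,K]$ with the group of integral 1-cycles. This map sends $prp^{-1}$ to the boundary of the cell attached along $r$ at the vertex $p$.
\end{proof}

In particular, $\Area_g$ is subadditive and invariant under inversion and conjugation. For words $u,v$ representing the same element of $G$ we put
\[ d(u,v):=\Area_g(uv^{-1}). \]
Then $d$ satisfies the triangle inequality, and $d(puq,pvq)=d(u,v)$.

\begin{remark}
\label{rem:FP2}
If $\FA_G$ takes finite values, then the Cayley complex has trivial first homology, so $G$ is of type $\FP_2$. Some authors define $\FA_G(n)$ using all integral 1-cycles of norm at most $n$. Such a cycle is a sum of loops of total length at most $n$, so a bound $Cn^3$ has the same meaning for both definitions.
\end{remark}

\section{Diagonal amalgams}
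\label{sec:amalgams}

\subsection{Triple systems}

A {\bf triple system} is a finite set $E$ of points together with a set $T$ of ordered triples $\tau=(a,b,c)$ of distinct points. We call $a$ and $b$ the {\bf summands} of $\tau$, and $c$ its {\bf sum}. The {\bf incidence graph} $\cI$ has vertex set $E\sqcup T$, with an edge from each triple to each of its three points.

\begin{proposition}
\label{prop:system}
There is a non-empty triple system such that:
\begin{enumerate}[\rm (T1)]
\item the group $P=\langle E\mid ab=c \text{ for }(a,b,c)\in T\rangle$ is perfect;
\item $\cI$ is connected and has girth at least $24$;
\item there is a function $\lambda:E\to\{0,1,2,3\}$ with $\lambda(c)>\max\{\lambda(a),\lambda(b)\}$ for all $(a,b,c)\in T$.
\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{app}. We fix such a system once and for all. All constants below depend only on it.

\subsection{The group}

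Let $\Gamma$ be a group with a finite generating set $X$, and write $|\gamma|$ for the word length of $\gamma\in\Gamma$. For each $e\in E$ take a copy $\Gamma_e$ of $\Gamma$, generated by a copy $X_e$ of $X$. If $w$ is a word in $X$, we denote by $w_e$ its copy in $X_e$. For each triple $\tau=(a,b,c)$ let $V_\tau=\Gamma\times\Gamma$, with the identifications
\[ \Gamma_a=\Gamma\times1,\qquad \Gamma_b=1\times\Gamma,\qquad \Gamma_c=\{(\gamma,\gamma):\gamma\in\Gamma\}. \]
We use $X_a\sqcup X_b\sqcup X_c$ as the generating set of $V_\tau$. The groups $\Gamma_e$ and $V_\tau$ are called the {\bf local groups}.

\begin{definition}
The {\bf diagonal amalgam} of $\Gamma$ is the direct limit $G$ of the local groups under the inclusions $\Gamma_e\subset V_\tau$, for $e\in\tau$.
\end{definition}

The group $G$ is generated by $\cA=\bigsqcup_{e\in E}X_e$. It is presented by the finite set
\[ \cR:=\big\{[x_a,y_b],\ x_ax_bx_c^{-1}\ :\ x,y\in X,\ (a,b,c)\in T\big\} \]
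together with the words $r_e$, where $e\in E$ and $r$ runs over a set of defining relators of $\Gamma$. So $G$ is finitely presented whenever $\Gamma$ is. \emph{Until the end of Section \ref{section:shortening}, genus areas are computed using only $\cR$.}

\begin{example}
For an arbitrary triple system the local groups can collapse. If both $(a,b,c)$ and $(a,c,b)$ are triples, then $\gamma_c=\gamma_a\gamma_b$ and $\gamma_b=\gamma_a\gamma_c$, so $\gamma_a^2=1$ for every $\gamma\in\Gamma$. We will see that (T2) prevents any collapse.
\end{example}

\subsection{Filling in the local groups}

The following proposition is where genus is used.

\begin{proposition}
\label{prop:local}
There is a constant $C_1$ such that every word $u$ in the generators of a local group which is trivial in that group satisfies
\[ \Area_g(u)\le C_1|u|^2. \]
\end{proposition}

\begin{proof}
Let $\tau=(a,b,c)$, and let $u$ be any word in the generators of $V_\tau$. We can replace each letter $x_c^{\pm1}$ by $(x_ax_b)^{\pm1}$ and then move all letters of $X_a^{\pm1}$ to the left. This uses at most $|u|+|u|^2\le2|u|^2$ relators from $\cR$, and turns $u$ into a word
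\begin{equation}
\label{eq:sort}
w_aw'_b,\qquad |w|,|w'|\le|u|.
\end{equation}
In particular, for any word $w$ in $X$, the word $w_aw_bw_c^{-1}$ is a product of at most $2|w|^2$ conjugates of elements of $\cR^{\pm1}$.

Now fix $e\in E$. By (T1), there is an identity in the free group $F(E)$ of the form
\[ e=\prod_{i=1}^{k}q_i\,(a_ib_ic_i^{-1})^{\pm1}q_i^{-1}\cdot\prod_{j=1}^{l}[s_j,t_j],\qquad (a_i,b_i,c_i)\in T. \]
Let $w$ be a word that is trivial in $\Gamma$. Apply to this identity the homomorphism $F(E)\to F(\cA)$ sending each point $f$ to $w_f$. Every $w_f$ is null, so the images of the $s_j$ and $t_j$ are null. We obtain an expression \eqref{eq:genus} for $w_e$ with genus $l$ and with at most $2k|w|^2$ relators. Since $E$ is finite, there is a constant $C_0$ such that $\Area_g(w_e)\le C_0|w|^2$ for all $e$ and all such $w$.

Finally, if $u$ is trivial in $V_\tau$, then the words $w,w'$ in \eqref{eq:sort} are trivial in $\Gamma$. So we can take $C_1=2+2C_0$.
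\end{proof}

We also need to compare lengths inside $V_\tau$, with no multiplicative loss.

\begin{lemma}
\label{lem:lengths}
Let $u$ be a word in the generators of $V_\tau$, and let $e\ne e'$ be points of $\tau$.
\begin{enumerate}[\rm (a)]
\item If $u$ represents $\gamma\in\Gamma_e$, then $|\gamma|\le|u|$.
\item If $u$ represents $\gamma^{-1}\gamma'$, with $\gamma\in\Gamma_e$ and $\gamma'\in\Gamma_{e'}$, then $|\gamma|\le|u|+|\gamma'|$.
\item If in {\rm (b)} the point $e'$ is a summand of $\tau$, then $|\gamma|\le|u|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the two projections $\Gamma\times\Gamma\to\Gamma$ sends generators to generators or to $1$. It kills the subgroup of one summand, and restricts to the canonical isomorphism on the subgroups of the other two points. For (a) and (b), apply a projection that does not kill $\Gamma_e$. For (c), apply the projection that kills $\Gamma_{e'}$.
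\end{proof}

\section{Cubic genus fillings}
\label{sec:cubic}

\subsection{The development}

Let $\cX$ be the 2-complex whose vertices are the elements $g\in G$, the cosets $g\Gamma_e$ (of {\bf type} $e$) and the cosets $gV_\tau$ (of {\bf type} $\tau$). Its triangles are
\[ \{g,\ g\Gamma_e,\ gV_\tau\},\qquad g\in G,\quad e\in\tau. \]

\begin{proposition}
\label{prop:develop}
The local groups inject into $G$, and $\cX$ is simply connected. The link of a vertex of type $\tau$ has girth at least $6$.
\end{proposition}

\begin{proof}
We use the developability theorem \cite[Theorem II.12.28]{BH}: if a simple complex of groups over a finite, simply connected, piecewise Euclidean complex has non-positively curved local developments, then its local groups inject into their direct limit, and the development is simply connected. In dimension two, the hypothesis means that every cycle in the link of a vertex of a local development has length at least $2\pi$.

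Our local groups, with the trivial group at the apex, form a simple complex of groups over the cone on $\cI$, whose development is $\cX$. Give each triangle the Euclidean metric with angle $\pi/6$ at the apex, $\pi/2$ at the point $e$, and $\pi/3$ at the triple $\tau$. The links are as follows.
\begin{itemize}
\item At the apex, the link is $\cI$, which has girth at least $12$.
\item At $e$, it is the complete bipartite graph on $\Gamma_e$ and the set of triples containing $e$, which has girth at least $4$.
\item At $\tau=(a,b,c)$, it is the bipartite graph joining each element of $V_\tau$ to its cosets modulo $\Gamma_a$, $\Gamma_b$ and $\Gamma_c$. These subgroups intersect pairwise trivially, so there are no 4-cycles and the girth is at least $6$.
\end{itemize}
Hence the theorem applies.
\end{proof}

Let $\cY\subset\cX$ be the graph spanned by the coset vertices. The link of $g\in G$ is a copy $g\cI\subset\cY$ of the incidence graph, which we call a {\bf chamber}. Notice that:
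\begin{equation}
\label{eq:edge}
\text{an edge $\{g\Gamma_e,gV_\tau\}$ lies in the chamber $h\cI$ if and only if $h^{-1}g\in\Gamma_e$.}
\end{equation}

\begin{lemma}
\label{lem:shell}
Let $p$ be a based closed edge path in $\cY$, of positive length, with no two consecutive edges inverse to each other. Then $p=p'Qp''$, where $Q$ has length at least $18$ and lies in a chamber, and the endpoints of $Q$ are joined in that chamber by a path $S$ of length at most $6$.
\end{lemma}

\begin{proof}
By van Kampen's lemma, $p$ bounds a reduced disc diagram $D$ in $\cX$. Since $D$ is reduced, the link of each interior vertex of $D$ maps to a link of $\cX$ without backtracking.

Each triangle of $D$ has exactly one vertex mapping to an element of $G$, and these vertices are interior. Merge the triangles around each of them into one polygon. The boundary of a polygon maps to a closed path without backtracking in a chamber, so it has length at least $24$. At an interior vertex whose type is a triple there are at least six triangles, hence at least three corners of polygons.

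Recall that a piece of the polygonal diagram $D$ is a path of interior edges whose inner vertices are interior and of valence two. The types of vertices alternate between points and triples, so pieces have length at most $2$. Hence $D$ satisfies the small cancellation condition $C(6)$.

We now apply Greendlinger's lemma in the form of \cite[Theorem 9.4]{MW}: a $C(6)$ disc diagram is a single vertex, or a single 2-cell, or contains at least two spurs or shells. Here a spur is an edge ending at a vertex of valence one. A shell is a 2-cell whose boundary consists of a subpath $Q$ of the boundary cycle of $D$ and a path $S$ made of at most three pieces.

If $D$ is a single 2-cell, take $Q=p$ and $S$ constant. Otherwise, at most one spur or shell has the base point of $p$ as its tip or in the interior of its outer path. Any other spur would give two consecutive inverse edges in $p$. So there is a shell whose outer path $Q$ is a subpath of $p$. For this shell, $|S|\le6$ and $|Q|\ge24-6$.
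\end{proof}

\subsection{Shortening loops}
\label{section:shortening}

Fix $e_0\in E$, and let $*$ be the vertex $\Gamma_{e_0}$ of $\cY$.

\begin{definition}
A {\bf labelled loop} of length $m\ge0$ is an edge path $y_1\cdots y_m$ in $\cY$, with vertices $*=v_0,v_1,\dots,v_m=*$, together with words $u_0,\dots,u_m$ such that:
\begin{enumerate}[(i)]
\item $u_i$ is a word in the generators of the local group given by the type of $v_i$;
\item $y_i$ lies in the chamber $g_i\cI$, where $g_i\in G$ is represented by $u_0\cdots u_{i-1}$.
\end{enumerate}
The {\bf word} of the labelled loop is $u_0\cdots u_m$.
\end{definition}

\begin{lemma}
\label{lem:loop}
Every word $u$ in $\cA$ representing an element of $\Gamma_{e_0}$ is the word of a labelled loop of length at most $(|u|+1)\diam\cI$.
\end{lemma}

\begin{proof}
Start at $*$ and read $u$ from left to right. Suppose the prefix read so far represents $g$, the current vertex lies in $g\cI$, and the next letter is $x\in X_e^{\pm1}$. Walk along a shortest path in $g\cI$ to $g\Gamma_e$, and append $x$ to the word at that vertex. This vertex also lies in $gx\cI$, so we can continue. After the last letter, walk in $u\cI$ to $u\Gamma_{e_0}=*$.
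\end{proof}

The next proposition shortens a labelled loop without making its word longer.

\begin{proposition}
\label{prop:shorten}
Let $u$ be the word of a labelled loop of length $m>0$, with $|u|\le n$. Then there is a labelled loop of length $m'<m$ whose word $u'$ represents the same element of $G$ and satisfies
\[ |u'|\le|u|,\qquad d(u,u')\le 38\,C_1(m-m')\,n^2. \]
\end{proposition}

\begin{proof}
For each $i$, let $e_i$ be the point which is the type of one of the endpoints of $y_i$. The letters $X_{e_i}$ are among the generators of the local groups at both endpoints of $y_i$. Since the local groups inject, an equality in $G$ between elements of one local group holds already in that group. There are two cases.
\medskip

\emph{Case 1: $y_{i+1}$ is the inverse of $y_i$ for some $i$.} This edge lies in both $g_i\cI$ and $g_{i+1}\cI$, so by \eqref{eq:edge} the word $u_i$ represents an element of $\Gamma_{e_i}$. This element is represented by a word $w$ in $X_{e_i}$ with $|w|\le|u_i|$: this is clear if $v_i$ has type $e_i$, and otherwise it is Lemma \ref{lem:lengths}(a). Delete the two edges and put the word $u_{i-1}wu_{i+1}$ at $v_{i-1}=v_{i+1}$. The result is a labelled loop of length $m-2$ whose word $u'$ is no longer than $u$. By Proposition \ref{prop:local}, $d(u,u')\le4C_1n^2$.
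\medskip

\emph{Case 2: there is no such $i$.} Take the paths $Q=y_j\cdots y_k$ and $S$ of Lemma \ref{lem:shell}, lying in a chamber $h\cI$. By \eqref{eq:edge},
\[ \gamma_i:=h^{-1}g_i\in\Gamma_{e_i}\qquad (j\le i\le k). \]
For $j\le i<k$, the word $u_i$ represents $\gamma_i^{-1}\gamma_{i+1}$. If the type of $v_i$ is a point, then $e_i=e_{i+1}$. If it is a triple, then $e_i\ne e_{i+1}$, because $Q$ does not backtrack. By the triangle inequality in the first situation, and by Lemma \ref{lem:lengths}(b) for $u_i$ and $u_i^{-1}$ in the second, we have
\begin{equation}
\label{eq:step}
\big|\,|\gamma_i|-|\gamma_{i+1}|\,\big|\le|u_i|\qquad (j\le i<k).
\end{equation}
We claim that
\begin{equation}
\label{eq:ends}
|\gamma_j|+|\gamma_k|\le|u_j|+\dots+|u_{k-1}|.
\end{equation}

The path $Q$ has at least $17$ inner vertices, so at least $8$ of them have a triple as their type. Consider the first four of these. If $Q$ left each of the four through its sum, then it would enter each through a summand, and $\lambda$ would increase four times in a row. This is impossible by (T3). So one of the four, say $v_s$, is such that $e_{s+1}$ is a summand. Lemma \ref{lem:lengths}(c) gives $|\gamma_s|\le|u_s|$, and then \eqref{eq:step} gives
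\[ |\gamma_j|\le|u_j|+\dots+|u_s|. \]
The same argument for the reversed path gives a vertex $v_t$, among the last four whose type is a triple, with
\[ |\gamma_k|\le|u_t|+\dots+|u_{k-1}|. \]
Since $s<t$, the claim follows.

Choose a shortest word $w^{(i)}$ in $X_{e_i}$ for each $\gamma_i$. By \eqref{eq:step} and \eqref{eq:ends}, $|w^{(i)}|\le2n$. For $j\le i<k$, the word $w^{(i)}u_i(w^{(i+1)})^{-1}$ has length at most $5n$ and is trivial in the local group at $v_i$. Applying Proposition \ref{prop:local} to each of these words and cancelling, we find
\begin{equation}
\label{eq:cost}
d\big(u_j\cdots u_{k-1},\ (w^{(j)})^{-1}w^{(k)}\big)\le25\,C_1|Q|\,n^2.
\end{equation}

Now replace $Q$ by $S$. Put the word $u_{j-1}(w^{(j)})^{-1}$ at $v_{j-1}$, empty words at the inner vertices of $S$, and the word $w^{(k)}u_k$ at $v_k$. If $S$ is constant, concatenate the two words. The prefix read before $S$ represents $g_j\gamma_j^{-1}=h$, and the prefixes read before the other edges represent the same elements as before. So the result is a labelled loop.

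Its word satisfies $|u'|\le|u|$ by \eqref{eq:ends}. Also, $m-m'=|Q|-|S|\ge\frac23|Q|$, so \eqref{eq:cost} gives the required bound on $d(u,u')$.
\end{proof}

\begin{theorem}
\label{thm:amalgam}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be any finitely generated group and $G$ its diagonal amalgam. Then $\Gamma\simeq\Gamma_{e_0}$ embeds isometrically in $G$, and every null word $u$ satisfies
\[ \Area_g(u)\le C|u|^3 \]
with respect to the finite set $\cR$.
\end{theorem}

\begin{proof}
The map $\Gamma_{e_0}\to G$ is injective by Proposition \ref{prop:develop}. Let $u$ be a word of length $n\ge1$ representing an element of $\Gamma_{e_0}$. Take the labelled loop of Lemma \ref{lem:loop}, and apply Proposition \ref{prop:shorten} until the length of the loop is zero. We obtain a word $w$ in $X_{e_0}$, representing the same element as $u$, such that
\[ |w|\le n,\qquad d(u,w)\le38\,C_1(n+1)\,n^2\diam\cI. \]
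The first inequality shows that the embedding is isometric. If $u$ is null, then $w$ is trivial in $\Gamma_{e_0}$, so $\Area_g(w)\le C_1n^2$ by Proposition \ref{prop:local}. Hence we can take $C=C_1(1+76\diam\cI)$.
\end{proof}

\subsection{The embedding theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Gamma$ is finitely presented, then its diagonal amalgam $G$ has a finite presentation on $\cA$ whose relators include $\cR$. Adding relators cannot increase genus areas, so the result follows from Theorem \ref{thm:amalgam}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:word}]
By Higman \cite{Hi}, there is a finitely presented group $\Gamma$ containing every recursively presented group. Apply Theorem \ref{thm:main} to $\Gamma$. By the Novikov--Boone theorem, the resulting group $G$ has a finitely generated subgroup with unsolvable word problem. Hence $G$ has unsolvable word problem, and so $\delta_G$ has no recursive upper bound.
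\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FP2}]
Every countable group embeds in a two-generator group $\Gamma$ \cite{HNN}. Apply Theorem \ref{thm:amalgam} to $\Gamma$ and use Remark \ref{rem:FP2}.
\end{proof}

\section{Groups without perfect subgroups}
\label{sec:perfect}

A bound on the area of a disc leaves only finitely many diagrams to inspect. For a surface with genus one must also check that the words on its handles are null, which is another instance of the word problem. Iterating this check gives the following result.

\begin{proposition}
\label{prop:handles}
Let $G=\langle\cA\mid\cR\rangle$ be any finitely presented group such that $\FA_G$ is bounded by a recursive function. Then there is a set $U$ of words which contains all null words, has recursively enumerable complement, and generates a perfect subgroup of $G$.
\end{proposition}

\begin{proof}
Let $f$ be a recursive upper bound for $\FA_G$, and let $\rho$ be the maximal length of a relator. A {\bf certificate} for a word $u$ of length $n$ consists of:
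\begin{itemize}
\item a connected based 2-complex $\Sigma$, with at most $n+\rho f(n)$ edges and at most $f(n)$ 2-cells, whose edges are oriented and labelled by $\cA$ and whose 2-cells are attached along loops labelled by relators;
\item a based loop labelled $u$ which is null-homologous in $\Sigma$;
\item a spanning tree of $\Sigma$.
\end{itemize}
The tree determines a free basis of the fundamental group of the 1-skeleton. We call the labels of the basis loops the {\bf handles} of the certificate. Up to isomorphism, each word has finitely many certificates, and they can be listed effectively.

The labels define a homomorphism $\pi_1(\Sigma)\to G$. By the Hurewicz theorem, $u$ represents an element of the commutator subgroup of the subgroup generated by the handles.

Every null word $u$ has a certificate whose handles are null. Indeed, by Lemma \ref{lem:hurewicz} the cycle $[u]$ bounds a chain of norm at most $f(n)$ in the Cayley complex. Form the union of the loop traced by $u$ with the closed cells in the support of this chain, and let $\Sigma$ be the connected component containing the loop. The part of the chain lying in $\Sigma$ still has boundary $[u]$. All loops in $\Sigma$ have null labels, since $\Sigma$ lies in the Cayley complex.

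Now let $U_0$ be the set of all words, and let $U_{k+1}$ be the set of words having a certificate with all handles in $U_k$. By induction, the sets $U_k$ decrease, contain all null words, and are decidable uniformly in $k$. So $U:=\bigcap_kU_k$ contains all null words and has recursively enumerable complement.

If $u\in U$, then one of its finitely many certificates has all its handles in $U_k$ for infinitely many $k$, and hence in $U$. Therefore the subgroup of $G$ generated by $U$ is contained in its own commutator subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perfect}]
If the word problem is solvable, then $\delta_G$ is recursive and bounds $\FA_G$. Conversely, suppose that $\FA_G$ has a recursive upper bound. Since $G$ has no non-trivial perfect subgroup, the set $U$ of Proposition \ref{prop:handles} is the set of null words. This set and its complement are then both recursively enumerable, so it is decidable.
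\end{proof}

\begin{example}
Kharlampovich \cite{Kh} constructed a finitely presented solvable group with unsolvable word problem. By Theorem \ref{thm:perfect}, its homological Dehn function has no recursive upper bound. By Theorem \ref{thm:main}, it nevertheless embeds isometrically in a finitely presented group whose homological Dehn function is at most cubic.
\end{example}

\section{Some open questions}
\label{sec:open}

The exponent $3$ arises from a linear number of steps, each of quadratic cost. We have not shown that it is optimal. By the results on hyperbolicity quoted in the introduction, it cannot be lowered below $2$. We end with three problems.
\begin{enumerate}[Q1.]
\item Is there a finitely presented group with unsolvable word problem and quadratic homological Dehn function?
\item Does every finitely presented group embed in a finitely presented group with quadratic homological Dehn function?
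\item How fast can $\delta_G$ grow if $G$ is residually finite and $\FA_G$ is polynomially bounded?
\end{enumerate}

\appendix
\section{On triple systems of large girth}
\label{app}

We will use the fact that every finite connected graph has a finite connected cover of girth at least $24$. To see this, use the residual finiteness of its fundamental group to choose a normal subgroup of finite index avoiding the finitely many non-trivial conjugacy classes represented by closed paths of length less than $24$.

\begin{proof}[Proof of Proposition \ref{prop:system}]
Condition (T1) says that all points vanish in the abelian group generated by $E$ with relations $a+b=c$. We first make one point vanish, and then use it to kill the others.
\medskip

\emph{Step 1.} Consider the graph with two vertices, marked $+$ and $-$, joined by three edges coloured $a$, $b$ and $c$. Take a finite connected cover of girth at least $24$. Let the points be the edges of the cover. Each vertex of the cover gives a triple, consisting of its three edges in the order $a,b,c$. Every point lies in one positive and one negative triple, in the same position.

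Choose a point $e$ of colour $a$, and replace it in its negative triple by a new point $e'$. Add one more point $z$ and the triple $(e,z,e')$. Call the new set of points $E_1$ and the new incidence graph $\cI_1$. This graph is obtained from the cover by subdividing edges and attaching one pendant edge, so it is connected and has girth at least $24$.

Add the relations $a+b-c=0$ over the positive triples, and subtract those over the negative triples. All terms cancel except $e$ and $e'$, and we get $e=e'$. The relation $e+z=e'$ then gives $z=0$.

Set $\lambda(z)=0$, $\lambda(e')=2$, $\lambda=1$ on the original points of colours $a$ and $b$, and $\lambda=3$ on those of colour $c$. Then (T3) holds for this system.
\medskip

\emph{Step 2.} For each $p\in E_1\setminus\{z\}$, attach to $\cI_1$ a new vertex $\tau_p$ with three edges. Two of them go to $z$ and are marked as first and second summand. The third goes to $p$ and is marked as the sum. Call the resulting graph $\cJ$, and let $\cJ'$ be obtained from it by collapsing $\cI_1$ to a vertex.

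Choose a finite connected cover $\widetilde{\cJ}'\to\cJ'$ of girth at least $24$, and pull it back to a cover $\cI\to\cJ$. The preimage of $\cI_1$ is a disjoint union of copies of $\cI_1$, and collapsing each of them gives $\widetilde{\cJ}'$. In particular, $\cI$ is connected.

A simple cycle in $\cI$ either lies in a copy of $\cI_1$, or projects to a non-constant closed path without repeated edges in $\widetilde{\cJ}'$. In both cases its length is at least $24$. So $\cI$, with the lifted markings, is the incidence graph of a triple system satisfying (T2).

The pull-back of $\lambda$ satisfies (T3), because $\lambda(p)>\lambda(z)$ for all $p\ne z$. Finally, every lift of $z$ vanishes by Step 1, and every other point is the sum of a triple whose summands are lifts of $z$. This proves (T1).
\end{proof}

\end{document}
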